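\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\bfe}{\mathbf e}
\newcommand{\ho}{\hat\omega}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf On the measure of invariant tori in arbitrary non--degenerate analytic nearly--integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $h(y)+\e f(y,x)$ be real--analytic, with $h$ non--degenerate in the sense of Kolmogorov or isoenergetically. We show that primary and secondary KAM tori fill the phase space up to a set of measure $\e^{1-o(1)}$. No convexity or steepness is required of $h$, and no genericity of $h$ or $f$. The exponent $1$ is the one that Arnold, Kozlov and Neishtadt conjectured for generic systems, and it cannot be improved in this class. For trigonometric polynomials, and for the generic potentials of Biasco and Chierchia, the bound becomes $\e|\log\e|^b$. The main step is a quantitative proof that no well of an analytic periodic potential is nearly isochronous.
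\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let
\begin{equation}\label{ham}
H_\e(y,x)=h(y)+\e f(y,x),\qquad (y,x)\in\cU\times\T^n,\quad \T=\R/2\pi\Z,
\end{equation}
be real--analytic, and let $\omega=h'$ be the frequency map. If $h$ is non--degenerate, most of its invariant tori survive for small $\e$. These {\sl primary} tori leave out a set of measure $O(\sqrt\e)$ \cite{Laz,Nei,Po}, and the pendulum shows that this is sharp.

The gaps lie along the simple resonances $\omega\cdot k=0$. There, averaging leaves one degree of freedom, whose librations give rise to {\sl secondary} tori \cite{MNT}. Arnold, Kozlov and Neishtadt \cite[Remark 6.8]{AKN} conjectured that, once all tori are counted, the remaining ``non--torus set'' has measure of order $\e$ in generic systems with $n\ge3$.

Biasco and Chierchia \cite{BC20} proved that, for generic potentials, the averaged potential at resonances of high order looks like a cosine. In \cite{BC23} they obtained the bound $\e|\log\e|^b$ for $h=|y|^2/2$ and generic $f=f(x)$. An extension to strictly convex $h$ is outlined in \cite{BBCZ}, where perturbations depending on the actions are left as a much harder problem.

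Here we prove that {\sl the hypotheses of the classical KAM theorem alone imply that the non--torus set has measure at most $\e^{1-o(1)}$.} The general plan is that of \cite{BC20,BC23}: average, integrate the resonant system, check a non--degeneracy condition, and apply KAM theory. Two new difficulties arise.

\medskip\noindent
{\bf (a)} {\sl Without convexity, resonant orbits are not confined to a $\sqrt\e$--neighbourhood.} Their excursions have size $\sqrt{\e/|a|}$, where $a$ is the second derivative of $h$ along $k$. This coefficient may vanish, even identically. Orbits then cross other resonances, and the averaged system need not resemble a pendulum; compare the meandering tori of \cite{KKP} and the drift in \cite{BK}. We describe all these obstructions by one distance function $\rho$ on the resonance, and discard the region $|\omega\cdot k|\,\rho\lesssim\e$. Its measure is $\e^{1-o(1)}$ for every $h$ (\S\ref{geo}).

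\medskip\noindent
{\bf (b)} {\sl Without genericity, the averaged potential is an arbitrary analytic function.} It may have many degenerate critical points, and it may be far smaller on the real line than in the complex strip. One of its wells could be isochronous to high accuracy, and then KAM theory would not apply. We bound this accuracy in \S\ref{wells}.

The starting point is Abel's formula for the width of a well in terms of its period \cite[\S12]{LL}, \cite{Ur}. In an isochronous well the two turning points differ by a known analytic function of the energy. At non--real energies they lie on opposite sides of the real axis, so this difference bounds the imaginary part of each. That bound lets us continue them through a region of definite size, however many complex critical points the potential has.

\section{Statements}\label{stat}

{\bf Assumption A.} {\sl $n\ge2$ and $\cU\subset\R^n$ is open and bounded. The functions $h$ and $f$ are real--analytic. They are holomorphic near $\overline\cU$ and near $\overline\cU\times\{|\Im x_j|\le s\}$ respectively, with $0<s\le1$. The $n\times(n+1)$ matrix $(\omega,h'')$ has rank $n$ on $\cU$.}

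\medskip
The rank condition is Bruno's \cite{Br}. It holds if $\det h''\neq0$, and also if $h$ is isoenergetically non--degenerate.

A {\sl KAM torus} is an analytically embedded invariant Lagrangian $n$--torus on which the flow is analytically conjugate to a Diophantine linear flow. Fix a compact set $D\subset\cU$. The {\sl non--torus set} $\mathcal N_\e$ consists of the points of $D\times\T^n$ that lie on no KAM torus of $H_\e$ contained in $\cU\times\T^n$. We write $\meas$ for outer Lebesgue measure.

For integer vectors, $|k|=\sum|k_j|$. For primitive $k\in\Z^n$ set
\[
f^k(y,\theta)=\sum_{j\ne0}f_{jk}(y)e^{ij\theta},\qquad
\|f^k(y)\|_t=\sup_{|\Im\theta|\le t}|f^k(y,\theta)|.
\]
The {\sl effective degree} of $f$ is
\begin{equation}\label{deg}
N=N(\e)=1+\sup\Big\{\log\frac{\|f^k(y)\|_{s/4}}{\|f^k(y)\|_0}:\ k\text{ primitive},\ y\in\overline\cU,\ \|f^k(y)\|_0\ge\e\Big\},
\end{equation}
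with $\sup\emptyset=0$. Finally, put
\begin{equation}\label{Lam}
L=\log(1/\e),\qquad \Lambda=(3L/N)^N .
\end{equation}
When $1\le N\le L$ one has $\Lambda\ge\max\{L,3^N\}$.

\begin{theorem}\label{main}
Under Assumption A there are $b,\e_0>0$ such that
\[
\meas\mathcal N_\e\le\e\,\Lambda^b\qquad(0<\e<\e_0).
\]
Moreover:
\begin{itemize}
\item[\rm(i)] For every $f$ one has $N=o(L)$. Hence $\meas\mathcal N_\e=O(\e^\beta)$ for every $\beta<1$.
\item[\rm(ii)] Suppose there is $c>0$ such that, for all but finitely many primitive $k$, either $f^k\equiv0$ or $\|f^k(y)\|_0\ge c^{|k|}$ on $\overline\cU$. Then $N$ is bounded. Hence $\meas\mathcal N_\e\le\e|\log\e|^{b'}$ for some $b'$ and all small $\e$.
\end{itemize}
\end{theorem}

\begin{remark}
(i) Part (ii) covers all trigonometric polynomials in $x$ and the generic classes of \cite{BC20,BC23}. It holds for every $h$ in Assumption A.

(ii) The exponent $1$ is optimal under Assumption A. Take the classical non--steep example
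\[
h=y_1y_2+\tfrac12\textstyle\sum_{j\ge3}y_j^2,\qquad f=\cos x_1,
\]
and let $D$ be a ball centred at $0$. Both $y_2$ and $y_1y_2+\e\cos x_1$ are conserved, and $\dot x_1=y_2$. So $y_1$ sweeps an interval of length $2\e/|y_2|$. Every orbit with $0<|y_2|<\e/\operatorname{diam}\cU$ leaves $\cU\times\T^n$, whence $\meas\mathcal N_\e\ge c\e$.

(iii) We do not remove the factor $\Lambda^b$, and we prove no lower bound for generic systems. The rate of the $o(1)$ depends on $f$ through $N$.
\end{remark}

\section{Analytic tools}

The letters $c,C$ denote positive constants independent of $\e$ and $k$, and $X\lesssim Y$ means $X\le CY$. We use freely the three--circles, two--constants, Koebe and Beurling theorems; see \cite{GM}.

We say that $g$ has {\sl index $m$} on a complex ball if it is holomorphic on the concentric ball four times larger, and its supremum there is at most $e^m$ times its supremum on the ball.

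\begin{lemma}[Remez inequality \cite{Bru,NSV}]\label{remez}
Let $g\not\equiv0$ have index $m\ge1$ on the unit ball of $\C^d$. Then $g$ has index $Cm$ on every ball of radius at most $1/4$ with real centre $|x|\le2$. For $0<t<1/2$,
\[
\meas\big\{x\in\R^d:\ |x|\le2,\ |g(x)|\le t^{Cm}\sup_{|z|\le1}|g|\big\}\le t .
\]
Here $C$ depends only on $d$.
\end{lemma}

The next statement is the standard consequence of the finite generation of the Bautin ideal.

\begin{lemma}[Analytic families \cite{FY,RY}]\label{bautin}
Let $F(a,z)$ be holomorphic near $\mathcal A\times\overline G$, where $\mathcal A$ is compact and $G\subset\C^d$ is a bounded convex domain. Let $G'$ be a non--empty open subset of $G\cap\R^d$. Then $\sup_G|F(a,\cdot)|\le C\sup_{G'}|F(a,\cdot)|$, with $C$ independent of $a\in\mathcal A$.
\end{lemma}

\begin{proof}[Proof of the claims on $N$ in Theorem \ref{main}]
We have $\|f^k(y)\|_{s|k|/2}\le C$. By the three--lines theorem, the logarithm in \eqref{deg} is at most
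\[
\frac1{2|k|}\log\frac{C}{\|f^k(y)\|_0}.
\]
By Lemma \ref{bautin} it is also bounded by a constant depending on $k$. Use the second bound for $|k|\le k_0$ and the first for $|k|>k_0$. This gives $\limsup N/L\le1/(2k_0)$ for every $k_0$. Under the hypothesis of (ii) it gives $N=O(1)$.
\end{proof}

On a complex ball of radius $r$ with real centre, let $\|P\|_{r,s}=\sup_y\sum_\ell|P_\ell(y)|e^{|\ell|s}$. The following is \cite[Proposition 4.1]{BC20}, combined with the usual estimate of Fourier tails.

\begin{lemma}[Normal form]\label{nf}
Let $\mathcal L\subset\Z^n$ be a lattice and $K\ge2$ an integer. Let $h+P$ be real--analytic. Assume that $|h'\cdot\ell|\ge\alpha$ on the ball for all $\ell\notin\mathcal L$ with $|\ell|\le K$, and that
\[
\vartheta:=2^{11}K^2\|P\|_{r,s}/(\alpha rs)<1 .
\]
Put $s_*=s(1-1/K)$. There is a real--analytic symplectic map $\Psi$, defined for radius $r/2$ and width $s_*$, which moves the actions by at most $\vartheta r/K$ and the angles by at most $\vartheta s$. It satisfies $(h+P)\circ\Psi=h+g+P_+$, where $g$ has Fourier modes only in $\mathcal L$ and, for $0<t<\min\{1,s_*\}$,
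\[
\Big\|g-\sum_{\ell\in\mathcal L}P_\ell e^{i\ell\cdot x}\Big\|_{r/2,s_*}\le\frac\vartheta K\|P\|_{r,s},\qquad
\|P_+\|_{r/2,s_*-t}\le5e^{-Kt}\|P\|_{r,s}.
\]
\end{lemma}

We also need a quantitative KAM theorem under R\"ussmann's non--degeneracy condition \cite{Ru}. It is proved in Appendix \ref{app}.

\begin{lemma}[KAM]\label{kam}
Let $R\ge R_0(n)$ and $e^{-R}\le\delta\le1$. Let $h(I)+P(I,\varphi)$ be real--analytic for $|I|<4\delta$, $|\Im\varphi_j|<\delta$, with $|h'|\le e^R$ and $|P|\le\exp(-R^8)$. Assume that
\[
\sup_{I\in\C^n,\ |I|<\delta}|\xi\cdot h'(I)|\ge e^{-R}\qquad\text{for every unit }\xi\in\R^n .
\]
Then KAM tori cover the real points with $|I|<\delta$, up to a set of measure $e^{-R}$.
\end{lemma}

\section{Analytic wells are not nearly isochronous}\label{wells}

Fix $0<\sigma\le1$ and $C_0\ge1$. In this section constants depend only on $\sigma$ and $C_0$. The numbers $1\le N\le L$ are arbitrary, $L$ is large, and $\Lambda=(3L/N)^N$.

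Let $V$ be non--constant, real--analytic and $2\pi$--periodic, with
\begin{equation}\label{V}
|V|\le C_0,\quad |V-V(0)|\le e^N\Gamma\quad\text{on }|\Im\theta|<\sigma,\qquad \Gamma:=\max_\R V-\min_\R V .
\end{equation}
By {\sl critical values} of $V$ we mean its values at the critical points in $|\Im\theta|\le\sigma/2$.

\begin{lemma}\label{basic}
The functions $V'$ and $V-E$, $E\in\C$, have at most $CN$ zeros per period in $|\Im\theta|\le\sigma/2$. For real $E$, every component of $\{|V-E|<\Gamma e^{-CN}\}$ that meets $\R$ has diameter less than $\sigma/4$.
\end{lemma}

\begin{proof}
The first claim is Jensen's formula. If the second failed, $|V-E|\le\Gamma e^{-CN}$ would hold on a continuum of definite size meeting $\R$. The two--constants theorem and \eqref{V} would then give $|V-E|<\Gamma/4$ on $\R$, which is absurd.
\end{proof}

\begin{proposition}\label{iso}
Let $q(\theta,E)$ be holomorphic for $|\Im\theta|<\sigma$, $|E|<10C_0$, and real for real arguments, with $|q-1|\le1/10$. Let $(\theta_-,\theta_+)$ be a bounded component of $\{V<E_0\}\cap\R$. Assume that its endpoints continue to holomorphic roots $\theta_\pm(E)$ of $V=E$ on $|E-E_0|<\delta$, where $\delta\ge e^{-C_0L}$, and that $|\Im\theta_\pm|\le\sigma/2$ there. Put
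\[
T(E)=\int_{\theta_-(E)}^{\theta_+(E)}\frac{q(\theta,E)}{\sqrt{E-V(\theta)}}\,d\theta .
\]
Then
\[
\eta:=\sup_{E_0<E<E_0+\delta}|T(E)-T(E_0)|\ \ge\ \exp(-\Lambda^C).
\]
\end{proposition}

\begin{proof}
Shift the energy so that $E_0=0$. As $E$ increases, the roots $\theta_\pm(E)$ move outwards, until one of them becomes a critical point at some level $E^\sharp\le\Gamma$. Assuming $\eta<\exp(-\Lambda^C)$ with $C$ large, we shall continue both roots holomorphically past $E^\sharp$. This is a contradiction.

\medskip\noindent
{\bf Step 1: Abel inversion.} For $E<0$, define $T(E)$ by the same integral over the set $(\theta_-(0),\theta_+(0))\cap\{V<E\}$. Put
\[
\bar q(\theta,E)=\frac1\pi\int_0^1\frac{q\big(\theta,V(\theta)+t(E-V(\theta))\big)}{\sqrt{t(1-t)}}\,dt,\qquad
M(\theta,E)=\int_{\theta_-(0)}^\theta\bar q(\theta',E)\,d\theta' .
\]
Then $M$ is holomorphic and $|M_\theta-1|\le1/10$. For real $E<E^\sharp$, let $A(E)$ be the integral of $\bar q(\cdot,E)$ over the set used for $T(E)$. Thus
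\begin{equation}\label{A}
A(E)=M(\theta_+(E),E)-M(\theta_-(E),E)\qquad(0\le E<E^\sharp).
\end{equation}
By Fubini's theorem, $\pi A(E)=\int_{-\infty}^ET(E')(E-E')^{-1/2}dE'$.

The function
\[
W(E)=\frac1\pi\int_{-\infty}^0\frac{T(E')}{\sqrt{E-E'}}\,dE'+\frac2\pi\,T(0)\sqrt E
\]
is holomorphic on $\C\setminus(-\infty,0]$. It is what $A$ would be if $T$ were constant for $E>0$. Hence $\Delta:=A-W$ is $O(\eta)$ on $(0,\delta)$.

For $\Re E\ge0$ the first term of $W$ has modulus at most $A(0)$. Both terms are positive for $E>0$. Therefore, if $E_1>0$ and $|\Delta(E_1)|\le1$, then
\begin{equation}\label{W}
|W|\lesssim1,\qquad |W'|\lesssim1/E_1\qquad\text{on }|E-E_1|\le E_1/2 .
\end{equation}

Let $c_1$ be the small constant fixed in Step 2. We say that a level $E_1\in[\delta/4,E^\sharp)$ is {\sl reached with accuracy $\mu$} if, on the disc $|E-E_1|\le c_1E_1$, the roots $\theta_\pm$ are holomorphic, $|\Im\theta_\pm|\le\sigma/2$, and $|\Delta|\le\mu$. Here $A$ is continued by \eqref{A}. By the two--constants theorem, $\delta/4$ is reached with accuracy $\eta^c$.

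\medskip\noindent
{\bf Step 2: a step of definite size.} {\sl If $E_1$ is reached with accuracy $\mu\le\exp(-L^4)$, then $(1+c_1)E_1$ is reached with accuracy $\mu^c$.}

It suffices to continue $\theta_\pm$ to $|E-E_1|\le10c_1E_1$, within $|\Im\theta|\le\sigma/2$. Indeed, $\Delta$ is then bounded on that disc, and the three--circles theorem applies. The radius found below does not depend on $c_1$ when $L$ is large, so it may be used to define $c_1$. By the symmetry $\theta\mapsto-\theta$ we need only treat $\theta_+$.

Differentiate \eqref{A} at $E_1$, where $\Delta'$ is negligible. The two boundary terms have the same sign, so \eqref{W} gives
\begin{equation}\label{slope}
|V'(\theta_\pm(E_1))|\gtrsim E_1 .
\end{equation}

Let $\theta_0=\theta_+(E_1)$, and let $r$ be a small constant. Let $\Omega$ be the component containing $\theta_0$ of
\[
\{|\theta-\theta_0|<r,\ |V(\theta)-E_1|<rE_1\}.
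\]
It is symmetric about $\R$, and simply connected by the maximum principle. Let $\chi$ map the unit disc conformally onto $\Omega$, with $\chi(0)=\theta_0$ and $\chi'(0)>0$. Since $V'$ is bounded, $\chi'(0)\ge e^{-CL}$. The function
\[
g=\frac{V\circ\chi-E_1}{rE_1}=\sum_{j\ge1}g_j\zeta^j
\]
has real coefficients, and $|g|<1$. We shall prove that $g_1\ge c$.

By \eqref{W}, if $r$ is small, the equation
\begin{equation}\label{iota}
M(\theta,V(\theta))-M(\iota,V(\theta))=W(V(\theta))
\end{equation}
defines a holomorphic function $\iota(\theta)$ on $\Omega$, with values within $Cr$ of $\theta_-(E_1)$. Near $\theta_0$, \eqref{A} gives $\iota(\theta_+(E))=\theta_-(E)+O(\mu)$. So the bounded function $(V\circ\iota-V)\circ\chi$ is $O(\mu)$ on $|\zeta|\le e^{-CL}$. Put $t=c_2/L$, with $c_2$ small. The three--circles theorem gives
\begin{equation}\label{near}
|V\circ\iota-V|\circ\chi\le\mu_1:=e^{-cL^2}\qquad\text{on }|\zeta|\le1-t .
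\end{equation}

{\sl Sign of $\Im g$.} Let $\zeta_0=\chi^{-1}(\theta_+(E_1+ie^{-C_2L}))$, with $C_2$ large. At this point $\Im V>2\mu_1$ and $\Im\iota<0$, because $\theta_-$ is a decreasing function of $E$. Let $\mathcal O$ be the component containing $\zeta_0$ of
\[
\{|\zeta|<1-t,\ \Im\zeta>0,\ \Im V\circ\chi>2\mu_1\}.
\]
By \eqref{near}, $V(\iota)$ is never real on $\mathcal O$. Hence $\iota$ is never real there, and $\Im\iota<0$ on $\mathcal O$.

Now take imaginary parts in \eqref{iota}, and use \eqref{W} and $\Re M_\theta\ge9/10$. On $\chi(\mathcal O)$ we find
\[
0<\Im\theta\le\Im\theta-\Im\iota\lesssim\Im V(\theta)/E_1 .
\]
By Koebe's distortion theorem, $\Im\chi(\zeta)\ge e^{-CL}\Im\zeta$ on the half--disc. So the boundary of $\mathcal O$ relative to the half--disc lies in the layer $\Im\zeta\le e^{CL}\mu_1$. The point $\zeta_0$ is above this layer, so $\mathcal O$ contains everything above it. Inside the layer $\Im g$ is negligible, by Cauchy's estimate. Thus $\Im g\ge-e^{-cL^2}$ on the upper half of $|\zeta|\le1-t$.

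{\sl Lower bound for $g_1$.} We have
\[
g_1(1-t)=\frac2\pi\int_0^\pi\Im g\big((1-t)e^{i\phi}\big)\sin\phi\,d\phi .
\]
Suppose $g_1$ is smaller than a suitable absolute constant. The sign information and $|g|<1$ then show that $\Im g$ is small in $L^2$ on $|\zeta|=1-t$. Since $g(0)=0$, so is $g$, say $\sum g_j^2(1-t)^{2j}\le1/4$.

By Lemma \ref{basic}, $g$ takes each value at most $CL$ times. The area formula gives $\sum jg_j^2\le CL$. For small $c_2$ it follows that
\[
\sum g_j^2\le\tfrac14+2t\sum jg_j^2\le\tfrac12 .
\]
So the boundary values satisfy $|g|<1$ on at least half of the unit circle. On that half, $|\chi-\theta_0|=r$. Beurling's estimate gives $\chi'(0)\gtrsim r$, and \eqref{slope} gives $g_1=\chi'(0)V'(\theta_0)/(rE_1)\ge c$.

In all cases, therefore, $g_1\ge c$. As $|g|<1$, the function $g$ has a holomorphic inverse on a disc of definite radius about $0$. Composing it with $\chi$ gives the required continuation of $\theta_+$.

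\medskip\noindent
{\bf Step 3: a long step.} {\sl Let $E_1$ be reached with accuracy $\mu$, and let $E_2>E_1$. Assume that $10E_2\le\Gamma e^{-CN}$ and that no critical value lies in the annulus $E_1/10<|E|<10E_2$. Put $l=\log(100E_2/E_1)$. Then $E_2$ is reached with accuracy $e^{CL}\mu^{l^{-C}}$.}

By Lemma \ref{basic}, every real root of $V=E$, with $E$ real and in the annulus, continues along all paths in the annulus and stays within $\sigma/4$ of its starting point. So $A$ continues from the positive axis to the universal cover of the annulus. Its restriction to the negative axis is a signed sum of at most $CN$ terms $M(\theta_j(E),E)$. This restriction also continues to the universal cover, as a function $A_-=O(N)$.

On the slit annulus, $T(0)\lesssim\delta^{-1/2}$ by \eqref{W}. The first term of $W$ is bounded by $C\int_\T(1+|\log|E-V(\theta)||)\,d\theta\lesssim L$, by Lemma \ref{remez}. On the slit, the formula for $W$ shows that its two boundary values add up to $2A$. Hence
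\[
W(Ee^{2\pi i})=2A_--W(E)
\]
continues $W$ to the universal cover.

In the variable $\log E$, the function $\Delta$ is therefore holomorphic and bounded by $e^{CL}$ on a rectangle of width $l$ and height $2l$. The points $\log E_1$ and $\log E_2$ are joined in it by a Harnack chain of $O(\log l)$ discs. The two--constants theorem proves the claim.

\medskip\noindent
{\bf Step 4: counting steps.} Call a level $E\in[\delta/4,E^\sharp]$ {\sl blocked} if $10E>\Gamma e^{-CN}$, or if some critical value has modulus in $(E/10,10E)$. The blocked levels form $O(N)$ intervals of total logarithmic length $O(N)$. We cross them by $O(N)$ applications of Step 2.

The other levels form $O(N)$ intervals of total logarithmic length $O(L)$. We cross each by Step 3. By the inequality of the arithmetic and geometric means, the product of the corresponding numbers $l$ is at most $\Lambda^C$.

So the accuracy never becomes worse than $\eta^{\Lambda^{-C}}$. If $\eta$ is as small as we assumed, this is below $\exp(-L^4)$, and the factors $e^{CL}$ are absorbed at each step. The process thus goes past $E^\sharp$.
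\end{proof}

\section{Geometry of resonances}\label{geo}

We return to \eqref{ham}, with $N,L,\Lambda$ as in \S\ref{stat}. By compactness it is enough to work near one point $y_0\in D$.

The rank condition gives $t\ne0$ with $\det(h''+t\,\omega\otimes\omega)\neq0$ at $y_0$. The Hamiltonian $e^{tH_\e}/t$ has the same KAM tori as $H_\e$, and its integrable part has invertible Hessian at $y_0$. Its perturbation is $\e e^{th}f+O(\e^2)$. The factor $e^{th}$ does not change the ratios in \eqref{deg}. So we may assume that
\[
H_\e=h+\e f+O(\e^2),\qquad \det h''(y_0)\ne0 .
\]

We use $\omega$ as a coordinate. Let $B$ be the real ball of radius $r_0$ about $\omega(y_0)$. We take $r_0$ so small that $\omega^{-1}$ is holomorphic and bi--Lipschitz on the complex ball $100B$, with values in the domain of $H_\e$ and real values in $\cU$.

Set
\begin{equation}\label{K}
K=\lceil\Lambda^{\nu}\rceil ,
\end{equation}
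where the large constant $\nu$ is fixed in \S\ref{end}. Since $N=o(L)$, we have $K=\e^{-o(1)}$. Also $K\ge L^\nu$ and $K\ge e^{\nu N}$. From now on $\e$ is small in terms of $\nu$, and the constants $C$ do not depend on $\nu$.

Let $k$ be primitive, $|k|\le K$, and let $\bfe$ be the unit vector along $k$. Write
\[
\omega=\ho+u\bfe,\quad \ho\perp\bfe,\qquad a(\omega)=h''(y)\bfe\cdot\bfe .
\]
The resonance is the hyperplane $u=0$. For real $\ho\in3B$ on it, define
\[
\rho_k(\ho)=\min\Big\{r_0,\ K^{-2}\min_{\ell\notin\Z k,\ |\ell|\le K}|\ho\cdot\ell|,\ \operatorname{dist}(\ho,Z_k)\Big\}.
\]
Here $Z_k$ is the set of complex zeros of $a$ on the resonance; we take $Z_k=\emptyset$ if $a$ vanishes identically there. The function $\rho_k$ is $1$--Lipschitz.

\begin{lemma}\label{rho}
{\rm(i)} $\meas_{n-1}\{\rho_k\le t\}\lesssim K^{n+3}t$.

{\rm(ii)} $|a(\ho')-a(\ho)|\le|a(\ho)|/100$ for complex $\ho'\perp\bfe$ with $|\ho'-\ho|\le c\rho_k(\ho)$.
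\end{lemma}

\begin{proof}
The projection of $\ell$ on $\bfe^\perp$ has length at least $1/K$. So $|\ho\cdot\ell|\le K^2t$ defines a slab of width $O(K^3t)$, and there are $O(K^n)$ such slabs.

Suppose $a\not\equiv0$ on the resonance. Apply Lemma \ref{bautin}, with a base point and an orthonormal frame as parameters, and then Lemma \ref{remez}. We find that $a$, its first derivatives along the resonance, and its restrictions to lines have bounded index on all balls with real centre, uniformly in $k$. Harnack's inequality for $\log|a|$ now gives (ii).

If $Z_k$ comes within $t$ of a real point, then $\sup|a|\lesssim t\sup|\nabla a|$ on the ball of radius $2t$ about it. By Lemma \ref{remez}, for some $j$ we have $|a|\lesssim t|\partial_ja|$ on half of the real ball of radius $t$. On almost every line parallel to the $j$th axis, $\partial_ja/a$ is a sum of boundedly many terms $1/(z-z_i)$ and a bounded term. So, for small $t$, that inequality holds on a subset of length $O(t)$ of the line. Fubini's theorem and Vitali's covering lemma complete the proof of (i).
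\end{proof}

Fix a small constant $c_0$.

\begin{proposition}[Covering]\label{cover}
The ball $B$ is covered by the following sets.
\begin{itemize}
\item[\rm(i)] The set $B^0$ where $|u|>\sqrt\e K^3$ for every primitive $k$ with $|k|\le K$.
\item[\rm(ii)] For each such $k$, cells
\[
B^{k,i}=\big\{|\ho-\ho_i|\le c_0\rho_i,\ \ \e K^8/(2\rho_i)\le|u|\le\sqrt\e K^3\big\},
\]
with $\rho_i=\rho_k(\ho_i)\ge\sqrt\e K^5$ and $\sum_i\rho_i^{n-2}\lesssim K^{n+4}$.
\item[\rm(iii)] A set $B^2$ of measure $O(\e K^{2n+12})$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $B^2$ be the union over $k$ of the sets $\{|u|\le\sqrt\e K^3,\ |u|\rho_k(\ho)\le\e K^8\}$ in $B$. By Lemma \ref{rho},
\[
\int\min\{1/\e,1/\rho_k\}\,d\ho\lesssim K^{n+3}L\le K^{n+4}.
\]
This gives (iii). A point outside $B^0\cup B^2$ has $\rho_k(\ho)\ge\sqrt\e K^5$ for some $k$. By Besicovitch's theorem, cover $\{\rho_k\ge\sqrt\e K^5\}$ with balls of radii $c_0\rho_i$ and bounded overlap. On each ball $\rho_i/2\le\rho_k\le2\rho_i$. So the same integral bounds $\sum\rho_i^{n-2}$.
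\end{proof}

\section{Averaging and non--degeneracy at simple resonances}

Fix a cell $B^{k,i}$, and write $\rho=\rho_i$, $a_0=|a(\ho_i)|$, $\sigma=s/4$. On the complex ball of radius $c\rho$ about $\omega^{-1}(\ho_i)$ we have $|\omega\cdot\ell|\ge\rho$ for $\ell\notin\Z k$, $|\ell|\le K$. Lemma \ref{nf} gives
\begin{equation}\label{avg}
H_\e\circ\Psi=\bar H+O(e^{-cK}),\qquad \bar H=h(y)+\e G(y,\theta),\quad\theta=k\cdot x .
\end{equation}
For $|\Im\theta|\le2\sigma$,
\begin{equation}\label{G}
G=f_0(y)+f^k(y,\theta)+O(K\e/\rho^2),\qquad |G|\lesssim1,\qquad|\partial_yG|\lesssim1/\rho .
\end{equation}
The map $\Psi$ moves the actions by $O(K\e/\rho)$. Hence $B^{k,i}\times\T^n\subset\Psi(\mathcal C\times\T^n)$, where
\[
\mathcal C=\big\{|\ho-\ho_i|\le2c_0\rho,\ \ \e K^8/(4\rho)\le|u|\le2\sqrt\e K^3\big\}.
\]
We take $c_0$ small compared with the constants $c$ in the radii $c\rho$.

\subsection{Action--angle variables}

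Write $y=\lambda+p\bfe$ with $\lambda\perp\bfe$. The flow of $\bar H$ preserves $\lambda$, and on each fibre it follows the level curves of $\bar H$ in the cylinder $(p,\theta)$. Call a closed level curve {\sl regular} if its length is at most $\e^{-C}$, its distance from the boundary of the complex domain is at least $\e^C$, and $|\nabla_{p,\theta}\bar H|\ge\e^C$ on it.

{\sl The $n$--torus over a regular curve has holomorphic action--angle variables on a complex neighbourhood of size $\e^{C'}$. The change of variables and its inverse have derivatives bounded by $\e^{-C'}$.}

To see this, first make $\theta$ a coordinate by a matrix of $SL(n,\Z)$ with entries at most $K$ \cite[Lemma A.1]{BC20}. Cover the curve by $\e^{-C}$ flow boxes, in which energy and time are holomorphic coordinates with bounds polynomial in $1/\e$. Passing to the next box shifts the time by a function of the energy and of $\lambda$, with polynomial bounds. Adding these shifts gives the period and the time parametrization, again with polynomial bounds. The other angles are obtained by quadrature. The period is at least $\e^C$, so the energy can be expressed in terms of the actions.

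The actions are related to
\[
(\lambda,J),\qquad J=\frac1{2\pi}\oint p\,d\theta,
\]
by a linear map which, with its inverse, has norm at most $K^C$. Write $\bar H=H_0(\lambda,J)$, and let $\langle\cdot\rangle$ be the time average. Then
\begin{equation}\label{freq}
\partial_\lambda H_0=\langle\partial_\lambda\bar H\rangle,\qquad
\partial_JH_0=2\pi\Big(\oint\frac{d\theta}{\partial_p\bar H}\Big)^{-1}.
\end{equation}

\subsection{Non--degeneracy of the averaged Hamiltonian}

\begin{proposition}\label{nd}
Outside a set of measure $O(\e K^2\rho^{n-2})$, every point of $\mathcal C\times\T^n$ lies over a regular curve. Moreover, for each large $C$ there is $C'$ such that, on the complex ball of radius $\e^C$ about the actions of the point,
\begin{equation}\label{ND}
\sup|\xi\cdot\nabla H_0|\ge\exp(-\Lambda^{C'})\qquad\text{for every unit }\xi\in\R^n .
\end{equation}
\end{proposition}

\begin{proof}
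Along a fibre, $du/dp=a$. By Lemma \ref{rho},
\begin{equation}\label{a}
a(\omega)=a(\ho_i)\,(1+\kappa)+O(|u|),\qquad|\kappa|\le1/100,
\end{equation}
on the complex ball of radius $c\rho$. Fix a large constant $C_1$.

\medskip\noindent
{\bf Case 1: $U:=|u|\ge C_1\sqrt{\e a_0}$ at the given point.} Consider the complex box of frequencies $\omega'$ with $|\ho'-\ho|\le c\rho$ and $|u'-u|\le U/4$. The level curve through $(\omega',\theta=0)$ is a graph over $\theta$. Along it $p$, and hence $\ho$, varies by $O(\e/U)=O(\rho K^{-8})$. By \eqref{a}, $u$ varies by $O((a_0+U)\e/U)$, which is a small multiple of $U$. Also $\e|\partial_yG|\lesssim\e/\rho\ll U$. In particular the real curves are regular.

On these curves \eqref{freq} reads $\nabla H_0=\langle\partial_y\bar H\rangle$, and the averaging weights have bounded total variation. After the box is rescaled to unit size, the map $\omega'\mapsto\nabla H_0$ is therefore close to the identity. By Cauchy's estimate, its differential at the centre has an inverse of norm at most $\e^{-C}$. This gives \eqref{ND}, even with a power of $\e$ on the right.

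\medskip\noindent
{\bf Case 2: $|u|<C_1\sqrt{\e a_0}$.} Replacing $H_\e$ by $-H_\e$ if necessary, assume $a(\ho_i)>0$. Put
\[
w=\sqrt{\e/a_0},\qquad d=Kw^2/\rho,\qquad \delta=K^2(w/\rho)^2 .
\]
The lower bound on $|u|$ in $\mathcal C$ gives $\sqrt\e\lesssim w\lesssim\rho K^{-8}$.

{\sl Reduction to a potential well.} By \eqref{a}, the fibre of the point meets the resonance within distance $O(w)$. We label fibres by the frequency $\ho$ at their resonant point $y_*=\lambda+p_*\bfe$. The function $h_*(\lambda)=h(y_*)$ satisfies
\begin{equation}\label{schur}
h_*'=\ho,\qquad |h_*''|\lesssim1/a_0,\qquad\det h_*''=\det h''/a .
\end{equation}
The last two facts hold because $h_*''$ is the Schur complement of $a$ in $h''$.

For bounded complex $P$, \eqref{G} and \eqref{a} give
\[
\bar H(y_*+wP\bfe,\theta)=h_*+\e\Big(\frac{a(\ho)}{2a_0}P^2+G(y_*,\theta)+O(w/\rho)\Big).
\]
By the Morse lemma with parameters there is a holomorphic substitution $P=P(Z,\theta,\ho)$ such that
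\begin{equation}\label{pend}
\bar H=h_*+\e\big(\tfrac12Z^2+V(\theta,\ho)\big),\qquad V=G(y_*,\theta)+O(w^2/\rho^2).
\end{equation}
It is defined for $|\ho-\ho_i|\le c\rho$, $|\Im\theta|\le\sigma$ and $|Z|\le C_2$, where $C_2$ is as large a constant as we wish. It satisfies
\begin{equation}\label{P}
|P_Z-1|\le1/50,\qquad|\partial_{\ho}P|+|\partial_{\ho}V|\lesssim1/\rho .
\end{equation}
Let $E=Z^2/2+V$. Denote by $(E_1,\ho_1)$ the values of $(E,\ho)$ at the given point. Then $|E_1|\le C$. Let $V_1=V(\cdot,\ho_1)$, and let $\Gamma$ be its oscillation on $\R$.

If $\Gamma\ge K\delta$, the errors in \eqref{G} and \eqref{pend} are $O(\delta/K)$. So $\|f^k(y_*)\|_0$ is comparable to $\Gamma$, and is much larger than $\e$. By \eqref{deg}, $V_1$ then satisfies \eqref{V} with $N+C$ in place of $N$.

{\sl The discarded set.} We discard the point in two situations:
\begin{itemize}
\item $\Gamma<K\delta$ and $E_1<\max V_1+\delta$;
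\item $\Gamma\ge K\delta$ and $E_1$ is within $\delta$ of a critical value of $V_1$.
\end{itemize}
An energy interval of length $\delta$ occupies area $O(w\sqrt\delta)$ in a fibre. By Lemma \ref{basic}, we therefore discard area $O(Kw\sqrt\delta)=O(K^2w^2/\rho)$ in each fibre. By \eqref{schur}, $d\lambda\lesssim a_0\,d\ho$. The total measure is $O(\rho^{n-1}a_0K^2w^2/\rho)=O(\e K^2\rho^{n-2})$.

{\sl A fixed contour.} For each remaining point we choose a contour $\gamma$ in the $\theta$--plane, of bounded length, on which $|V_1-E_1|\ge\delta/2$.

If the point rotates, then $E_1\ge\max V_1+\delta$, and $\gamma$ is the real circle.

Suppose it librates, between $\theta_-$ and $\theta_+$. Then $\delta\le\Gamma/K\le\Gamma e^{-\nu N}$. By Lemma \ref{basic}, every component of $\{|V_1-E_1|<\delta\}$ that meets $\R$ has diameter less than $\sigma/4$. It contains no critical point, so $V_1$ maps it conformally onto a disc. By symmetry its root is real. Thus only the components of $\theta_-$ and $\theta_+$ meet $[\theta_-,\theta_+]$. Let $\gamma$ be the dumbbell which runs around the two corresponding components of $\{|V_1-E_1|<\delta/2\}$ and both ways along the real segment between them. By Koebe's theorem, $\gamma$ has bounded length and $|V_1'|\gtrsim\delta$ inside its two loops.

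In both cases the level curve is regular. By \eqref{P}, $V$ changes by only $O(d/\rho)=O(\delta/K)$ when $\ho$ moves by $4d$. So $Z=\pm\sqrt{2(E-V)}$ is holomorphic and non--zero along $\gamma$ on the complex domain
\begin{equation}\label{box}
|E-E_1|<\delta/6,\qquad|\ho-\ho_1|<4d .
\end{equation}
There, $J=mp_*+(w/2\pi)\oint_\gamma P\,d\theta$, where $m\in\{0,\pm1\}$ is the winding number of the curve.

{\sl Failure of \eqref{ND} forces isochronicity.} Suppose $|\xi\cdot\nabla H_0|\le\eta$ on the ball of radius $\e^C$, where $\eta$ is smaller than every power of $\e$ that occurs below. Write $\xi=(\beta\hat\xi,\xi_n)$, with $\beta\ge0$ and $\hat\xi\perp\bfe$ a unit vector. Since $|\partial_JH_0|\ge\e^C$ and $|\partial_\lambda H_0|\le\e^{-C}$, we must have $\beta\ge\e^C$.

At fixed total energy, $\partial_\lambda J=-\partial_\lambda H_0/\partial_JH_0$. Hence $\hat\xi\cdot\partial_\lambda J$ is constant up to $O(\eta\e^{-C})$ on that ball. On the other hand, put $\zeta=h_*''\hat\xi$. Differentiating the formula for $J$ at fixed total energy gives
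\[
\hat\xi\cdot\partial_\lambda J=m\,\hat\xi\cdot\partial_\lambda p_*-\frac{w}{2\pi\e}\,Q(E,\ho),\qquad Q=\oint_\gamma\frac{\Phi}{Z}\,d\theta,
\]
where, by \eqref{schur} and \eqref{P},
\begin{equation}\label{Phi}
\Phi=P_Z\,\big(\hat\xi\cdot\ho+\e\,\zeta\cdot\partial_{\ho}V\big)-\e Z\,\zeta\cdot\partial_{\ho}P=P_Z\,\hat\xi\cdot\ho+O(d/K).
\end{equation}

The term containing $p_*$ does not depend on $E$. So $\partial_EQ=O(\eta\e^{-C})$ on a ball of radius $\e^C$ about $(E_1,\ho_1)$. The function $Q$ is holomorphic and bounded by $\e^{-C}$ on \eqref{box}. By the three--circles theorem,
\begin{equation}\label{small}
|\partial_EQ|\le\e^{-C}\eta^{c/L}\qquad\text{for }|E-E_1|\le\delta/8,\quad|\ho-\ho_1|\le2d .
\end{equation}

Choose $\ho_2=\ho_1\pm d\hat\xi$ so that $|\hat\xi\cdot\ho_2|\ge d$. By \eqref{P} and \eqref{Phi}, on the fibre $\ho_2$ the function $\tilde\Phi=\Phi/(\hat\xi\cdot\ho_2)$ satisfies $|\tilde\Phi-1|\le1/20$ for $|Z|\le C_2$ and $|\Im\theta|\le\sigma$.

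If the point rotates, then $\partial_E(\tilde\Phi/Z)=(Z\tilde\Phi_Z-\tilde\Phi)/Z^3$. For large $C_2$, Cauchy's estimate shows that the numerator is at most $-1/2$ on the real curve. Hence $|\partial_EQ|\gtrsim d$, which contradicts \eqref{small}.

If the point librates, then for real $E$ the quotient $Q/(\hat\xi\cdot\ho_2)$ equals $\pm\sqrt2\,T(E)$. Here $T$ is the function of Proposition \ref{iso}, with potential $V(\cdot,\ho_2)$ and
\[
q(\theta,E)=\tfrac12\big(\tilde\Phi(Z,\theta)+\tilde\Phi(-Z,\theta)\big),\qquad Z^2=2(E-V).
\]
The potential satisfies \eqref{V} with $N+C$ in place of $N$. By Rouch\'e's theorem in the two loops of $\gamma$, its turning points are holomorphic for $|E-E_1|<\delta/10$. Also $\delta\gtrsim\e$. So Proposition \ref{iso} applies, and with \eqref{small} it gives $\eta\ge\exp(-\Lambda^{C'})$.
\end{proof}

\section{Proof of the main result}\label{end}

It remains to prove $\meas\mathcal N_\e\le\e\Lambda^b$. We use the covering of Proposition \ref{cover}.

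\medskip\noindent
{\sl The non--resonant set.} About each point of $B^0$, apply Lemma \ref{nf} with $\mathcal L=\{0\}$ on a ball of radius $c\sqrt\e K^2$. The displacement of the actions is much smaller than this radius. The new Hamiltonian is $h(y)+\e G(y)+O(e^{-cK})$, with $\e G''=O(K^{-4})$. Its Hessian has a bounded inverse, so \eqref{ND} holds.

\medskip\noindent
{\sl The cells.} In each cell we have \eqref{avg} and Proposition \ref{nd}. The maps $\Psi$ preserve volume. So the sets discarded there have total measure
\[
\lesssim\sum_k\sum_i\e K^2\rho_i^{n-2}\lesssim\e K^{2n+6}.
\]

\medskip\noindent
{\sl Application of the KAM lemma.} Every point that is not over $B^2$ and has not been discarded is the centre of an action--angle chart of size $\e^C$. In that chart the Hamiltonian is $H_0+O(e^{-cK})$, and \eqref{ND} holds. These points are covered by the inner parts of at most $\e^{-C}$ charts.

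Apply Lemma \ref{kam} in each chart, with $R=\Lambda^{C''}$ and $C''$ large. None of the exponents $C,C',C''$ depends on $\nu$. So we may now fix $\nu>8C''$ in \eqref{K}, and then $e^{-cK}\ll\exp(-R^8)$. The charts together lose measure at most $\e^{-C}e^{-R}\le\e$. All the tori obtained lie in $\cU\times\T^n$.

Adding the measure of $B^2\times\T^n$, and summing over finitely many points $y_0$, we get
\[
\meas\mathcal N_\e\lesssim\e K^{2n+12}\le\e\Lambda^{b}
\]
for a suitable $b$. Since $\Lambda\to\infty$, the implied constant is absorbed by increasing $b$. If $N=o(L)$, then $\log\Lambda=N\log(3L/N)=o(L)$. If $N$ is bounded, then $\Lambda\le L^C$. Theorem \ref{main} follows. \qed

\appendix
\section{Proof of Lemma \ref{kam}}\label{app}

We use Arnold's scheme \cite{Ar}, with Lemma \ref{nf} as the iterative step. Constants depend only on $n$.

\medskip\noindent
{\sl A stable form of non--degeneracy.} For a real unit vector $\xi$, the function $\xi\cdot h'$ has index $O(R)$ on $|I|<\delta$. Let $m=\lceil CR\rceil$. By Lemma \ref{remez}, its supremum on the ball of radius $e^{-8R}$ about any real point $|I|\le3\delta/2$ is at least $e^{-4Rm}$. The Taylor terms of order greater than $m$ contribute at most $e^{-6Rm}$. Hence:

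\begin{quote}
$(*)$ At every real point, each function $\xi\cdot h'$ has a Taylor coefficient of order at most $m$ and modulus at least $e^{-CR^2}$. The derivatives of $h'$ of order at most $m+1$ are bounded by $e^{CR^2}$ on the complex domain under consideration.
\end{quote}

Let $h$ satisfy $(*)$ on the complex $10nr$--neighbourhood of a real cube of side $r\le e^{-R^3}$. There $\xi\cdot h'$ is a polynomial of degree $m$ plus a negligible remainder. So it has index $O(m)$, and supremum at least $r^{m+1}$. By Lemma \ref{remez},
\begin{equation}\label{sub}
|\xi\cdot h'|\ge r^{m+1}t^{Cm}\quad\text{on the cube, outside a fraction }t\text{ of it}.
\end{equation}

\medskip\noindent
{\sl The iteration.} Let $\tau=C'm$, with $C'$ a large integer. Put $r_0=1/\lceil e^{R^3}\rceil$ and $r_{j+1}=r_j^\tau$. Cover the real ball $|I|<\delta$ by a grid of cubes of side $r_0$.

At stage $j$ we have disjoint cubes of side $r_j$. On the complex $10nr_j$--neighbourhood of each, and on a strip of width at least $\delta/2$, we have a Hamiltonian $h_j+P_j$. Here $h_j$ satisfies $(*)$ and $|P_j|\le r_j^{\tau^3}$. This holds for $j=0$.

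Divide each cube into subcubes of side $r_{j+1}$. Keep those whose centre satisfies
\[
|\ell\cdot h_j'|\ge r_j^{\tau/2}\qquad\text{for }0<|\ell|\le1/r_j .
\]
On the complex $30nr_{j+1}$--neighbourhood of a subcube, these divisors vary by much less than $r_j^{\tau/2}$. So \eqref{sub}, with $t=r_j^{n+2}$, shows that the rejected subcubes form a fraction at most $r_j$ of the cube.

On each retained subcube apply Lemma \ref{nf}, with $\mathcal L=\{0\}$ and $K=1/r_j$, giving up $\delta2^{-j-2}$ of the strip. Then $\vartheta\le r_j^{\tau^3/2}$. The new remainder is at most $\exp(-r_j^{-1/2})\le r_{j+1}^{\tau^3}$. By Cauchy's estimates, the derivatives of $h_{j+1}-h_j$ of order at most $m+2$ are bounded by $r_j$. Since $\sum r_j\ll e^{-CR^2}$, property $(*)$ persists, with its bounds changed by at most a factor $2$ overall. The transformation is $r_{j+1}^3$--close to the identity in $C^1$. So the image of the subcube times $\T^n$ covers that set, apart from a fraction $r_j$.

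\medskip\noindent
{\sl The limit.} All the transformations preserve volume. The points lost at some stage therefore have total measure $O(\sum r_j)\le e^{-R}$.

Any other point determines a nested sequence of cubes. At their centres, the composed transformations converge on the strip of width $\delta/2$ to an analytic embedding of $\T^n$. Its image contains the point, and it is invariant and Lagrangian. The flow on it is linear, with frequency $\omega_\infty$ equal to the limit of $h_j'$ at the centres. For every $j$ and $0<|\ell|\le1/r_j$ we have $|\ell\cdot\omega_\infty|\ge r_j^{\tau/2}/2$. Since $r_j=r_{j-1}^\tau$, the vector $\omega_\infty$ is Diophantine with exponent $\tau^2$. \qed

\end{document}
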